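\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\bS}{\mathbb S}
\newcommand{\cH}{\mathcal H}\newcommand{\cX}{\mathcal X}\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}\newcommand{\cW}{\mathcal W}\newcommand{\cD}{\mathcal D}
\newcommand{\fM}{\mathfrak M}\newcommand{\q}{\mathsf q}\newcommand{\sC}{\mathsf C}
\newcommand{\ep}{\varepsilon}\newcommand{\ind}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
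\newcommand{\Tr}{\operatorname{Tr}}

\title{Conformal invariance in critical planar lattice models\\ without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary ferromagnetic nearest-neighbour model on $\Z^2$ with finitely many
spin values, at a critical point approached from its disordered phase. Assuming only a priori
bounds of Russo--Seymour--Welsh type on the correlations, we prove that every scaling limit of
the spin field along a set of scales of logarithmic density one is conformally covariant.
In particular, if the scaling limit exists, it is conformally covariant.

No form of exact solvability is used. The main ingredient is an infrared bound for the
logarithm of the corner transfer matrix, valid throughout the disordered phase of every such
model, from which we construct a stress tensor.
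\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Polyakov \cite{Pol70} predicted that critical lattice models are conformally invariant for a
general reason: at large scales they are invariant under rotations and dilations, and their
interaction is local. In two dimensions, Zamolodchikov \cite{Zam86} and Polchinski \cite{Pol88}
supported this by an argument for unitary field theories that possess a stress tensor.

The first proofs on the lattice took another road, through discrete holomorphic observables
\cite{Smi01,CHI15}. Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara \cite{DKKMO}
returned to Polyakov's programme and achieved its first step for the random-cluster model,
deducing rotational invariance from the star-triangle transformation. Progress has since been
rapid. The six-vertex height function converges to the Gaussian free field \cite{DKLM,ADHLMa}.
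Conformal invariance is now known for the random-cluster model on $\Z^2$ with $q=4$
\cite{ADHLMb} and with $1\le q\le4$ \cite{OAI}; see \cite{HM} for universality.

All the models just mentioned are solvable in some sense. These results therefore leave open
whether conformal invariance follows from locality and symmetry alone. We show that it does,
for planar reflection positive models satisfying a priori bounds. The obstacle is that a
lattice model comes with no stress tensor. We build one from Baxter's corner transfer matrix,
which exists whether or not the model is solvable.

\subsection{Definitions: nearest-neighbour models and their scaling limits}

Fix a finite set $\bS$. A \emph{model} is a symmetric positive semidefinite matrix
$M:\bS\times\bS\to(0,\infty)$. It gives the formal weight $\prod_{x\sim y}M(s_x,s_y)$ to
$s\in\bS^{\Z^2}$. Examples are the ferromagnetic Ising, Potts, clock, Ashkin--Teller,
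Blume--Capel and diluted Potts models.

A model is \emph{weakly mixing} if there are $C,c>0$ with the following property. For all
finite $V\subset\Lambda$, changing the boundary condition on $\Lambda$ changes the law of the
spins in $V$ by at most $C\sum_{x\in V,\,y\notin\Lambda}e^{-c|x-y|}$ in total variation.
This is the standard description of a disordered phase.

Fix a probability measure $\mu$ on $\bS^{\Z^2}$ and a function $\sigma:\bS\to\R$, and set
$\sigma_x:=\sigma(s_x)$. We make two assumptions.
\begin{itemize}
\item[(A)] $\mu$ is a weak limit of Gibbs measures of weakly mixing models.
\item[(H)] There are $C>0$, $\gamma\in(0,\frac12)$ and a non-increasing positive function $a$,
constant on $[0,1]$, such that $a(r)\le C(R/r)^\gamma a(R)$ for $1\le r\le R$ and, for $n\ge2$,
\[
\mu[\sigma_0\sigma_x]\ge C^{-1}a(|x|)^2,\qquad
\big|\mu[\sigma_{x_1}\cdots\sigma_{x_n}]\big|\le\prod_{j=1}^nC\,a(d_j),\quad
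d_j:=\min_{i\ne j}|x_i-x_j|.
\]
\end{itemize}
Assumption (A) holds at a continuous transition out of the disordered phase. Assumption (H)
is the form that crossing estimates take for spin correlations, with $a$ playing the role of a
one-arm probability. Constants in (H) are arbitrary, and no convergence or power law is assumed.

Identify $\R^2$ with $\C$ and fix a non-zero, non-negative $f_0\in C_c^\infty(\R^2)$.
For $L\ge1$, define the \emph{spin field}
\[
\Phi_L(f):=\Sigma_L^{-1/2}\sum_{x\in\Z^2}f(x/L)\,\sigma_x,
\]
with $\Sigma_L$ chosen so that $\mu[\Phi_L(f_0)^2]=1$. These random distributions are tight.
Let $\cX$ be the set of their subsequential limits in law as $L\to\infty$. We will see that
the moments of any $\Phi\in\cX$ have densities $S_n(z_1,\dots,z_n)$, which are real-analytic
at distinct points, and that $S_2>0$.

\begin{definition}
$\Phi\in\cX$ is \emph{conformally covariant} if there is $\Delta\in[0,\gamma]$ such that
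\[
S_n(z_1,\dots,z_n)=S_n(\varphi(z_1),\dots,\varphi(z_n))\prod_{j=1}^n|\varphi'(z_j)|^{\Delta}
\]
for every $n$, every M\"obius map $\varphi$, and all distinct $z_j$ with
$\varphi(z_j)\neq\infty$.
\end{definition}

For $\lambda>0$, let $\theta_\lambda\Phi$ be the field $f\mapsto\Phi(f(\cdot/\lambda))$,
normalised as above. Thus $\theta_\lambda\Phi_L=\Phi_{\lambda L}$. We call $\Phi$ \emph{scale
invariant} if $\theta_\lambda\Phi=\Phi$ in law for all $\lambda$.

\subsection{Conformal invariance of the spin field}

A set $\mathcal G\subset[1,\infty)$ has \emph{logarithmic density one} if
$\int_{\mathcal G\cap[1,N]}dL/L\sim\log N$.

\begin{theorem}[Conformal invariance at almost all scales]\label{thm:main}
Assume {\rm(A)} and {\rm(H)}. There is a set $\mathcal G$ of logarithmic density one such that
every subsequential limit of $\Phi_L$ along $\mathcal G$ is conformally covariant.
\end{theorem}

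\begin{theorem}[Scale invariance implies conformal invariance]\label{thm:scale}
Assume {\rm(A)} and {\rm(H)}. Every scale invariant $\Phi\in\cX$ is conformally covariant.
In particular, if $\Phi_L$ converges in law, then its limit is conformally covariant.
\end{theorem}

In Theorem~\ref{thm:main}, all three symmetries (rotations, dilations and inversions) are
conclusions.

\begin{remark}[What is not proved]
Assumptions (A) and (H) are expected to hold at the critical and tricritical points bordering
the disordered phase of the models listed above, where the predicted $\Delta$ is well below
$\frac12$. We do not verify them here for any model that is not exactly solvable. For the
critical Potts models with $q=2,3$, where much more is known, (A) follows from
\cite{Ale98,BD12,DST17}, and (H) from the Edwards--Sokal coupling and \cite{DST17,DMT21}.
We also do not prove that the limit is unique, and we work only in the full plane.
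\end{remark}

\subsection{An infrared bound for corner transfer matrices}

The input from the lattice is the following estimate, which requires neither criticality nor
(H). Let $\Omega$ be the ground state of the transfer matrix of a weakly mixing model. Its
restriction to the half-line $[y,\infty)$ has a density matrix $e^{-K_y}$, which is the fourth
power of the corner transfer matrix. See Section~\ref{sec:ctm} for the definitions.

\begin{theorem}[Infrared bound]\label{thm:IR}
There is a universal constant $C$ such that, for every weakly mixing model and every finitely
supported $g:\Z\to\R$ of sum zero,
\[
\Big\|\sum_yg(y)K_y\Omega\Big\|^2\le C\,|\bS|\int_{-\pi}^\pi|\hat g(p)|^2\frac{dp}{|p|}.
\]
\end{theorem}

Thus $K_y$ fluctuates at most like a Gaussian free field restricted to a line, uniformly up
to criticality. In the scaling limit, $K_y$ generates rotations about $y$. A difference of such
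operators therefore translates one half of the system relative to the other.
Theorem~\ref{thm:IR} says that this can be done at finite cost. The minimal cost is monotone
under rescaling, hence constant at almost all scales. When it is constant, the minimiser is
holomorphic and yields the stress tensor. Its Ward identities give conformal covariance.

Several ideas come from earlier work. The outline (monotone quantity, holomorphic stress
tensor, Ward identities) is that of \cite{Zam86,Pol88}. The corner transfer matrix is due to
Baxter \cite[Ch.~13]{Bax82}, and its interpretation as a Lorentz boost to Thacker \cite{Tha86}.
Monotonicity under inclusion of regions is the mechanism of the entropic $c$-theorem of Casini
and Huerta \cite{CH04}. Local generators of symmetries are studied in \cite{BDL86}. Morinelli
and Tanimoto \cite{MT19} derive M\"obius covariance from scale covariance for nets of operator
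algebras, under additional modular or additivity assumptions. Qiu \cite{Qiu} used axis and
diagonal reflections to prove isotropy of two-point functions. We need rotational invariance
only as a preliminary step (Sections~\ref{sec:hilbert} and~\ref{sec:rot}), and we make no claim
of novelty for it or for its proof.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} attaches a quantum field to each $\Phi\in\cX$. Theorem~\ref{thm:IR} is
proved in Section~\ref{sec:ctm} and transferred to the scaling limit in Section~\ref{sec:ward}.
The stress tensor is constructed in Section~\ref{sec:stress}. Theorems~\ref{thm:main}
and~\ref{thm:scale} are proved in Section~\ref{sec:conf}.

\section{Preliminaries}\label{sec:prelim}

Scalar products are antilinear on the left. The constants $C,c$ may change from line to line.

\subsection{Mixing and reflection positivity}\label{sec:mix}

A weakly mixing model has a unique Gibbs measure, which is the limit of the measures in
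boxes. It is therefore invariant under the symmetries of $\Z^2$. It is reflection positive
with respect to horizontal, vertical and diagonal lines through vertices, by the Markov
property. Since $M\ge0$, it is also reflection positive with respect to lines bisecting edges
\cite{FILS}. These properties pass to $\mu$.

We use two further facts about weakly mixing models. First, by \cite{Ale98}, events $E,E'$
depending on sets $V,V'$ satisfy
\begin{equation}\label{eq:ratio}
\Big|\frac{\mathbb P[E\cap E']}{\mathbb P[E]\,\mathbb P[E']}-1\Big|
\le C\sum_{x\in V,\,y\in V'}e^{-c|x-y|}
\end{equation}
whenever the right-hand side is small. Second, by \cite{MOS}, such a model is strongly mixing
in squares. Hence its Gibbs measure in a half-plane is unique for every boundary condition.
In particular, the two sides of a horizontal or vertical line are independent given the spins
on that line.

\subsection{Compactness}

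Set $X_L(g):=L\,\Sigma_L^{-1/2}\sum_{y\in\Z}g(y/L)\sigma_{(y,0)}$ for real
$g\in C_c^\infty(\R)$.

\begin{lemma}\label{lem:compact}
The family $(\Phi_L)$ is relatively compact, and convergence in law implies convergence of
moments. For $\Phi\in\cX$, the moments have densities satisfying
\begin{equation}\label{eq:Sn}
|S_n(z_1,\dots,z_n)|\le\prod_{j=1}^nC(1+d_j^{-\gamma})\qquad(n\ge2),
\end{equation}
and $S_2$ is positive and continuous off the diagonal. The field can be restricted to any line,
by an $L^2$ limit. Its restriction $X(g)$ to the horizontal axis is the limit of $X_L(g)$,
jointly with $\Phi_L\to\Phi$. The variables $\Phi(f)$ and $X(g)$ have all exponential moments.
\end{lemma}

\begin{proof}
By (H), $\Sigma_L\asymp L^4a(L)^2$. The correlation of the spins at $Lz_1,\dots,Lz_n$, divided
by $a(L)^n$, is at most $\prod_jC(1+(d_j\vee L^{-1})^{-\gamma})$. Order the points by abscissa,
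and let $g_1,\dots,g_{n-1}$ be the gaps. Each $d_j$ is at least one of the two gaps next to
$z_j$. The bound is thus at most $C^n\prod_i(1+(g_i\vee L^{-1})^{-2\gamma})$. As $2\gamma<1$,
this is uniformly integrable in the abscissae. Integrating, the limiting $n$-th moments of
$\Phi_L(f)$ and $X_L(g)$ are at most $C^n(n!)^{2\gamma}$. This gives compactness, convergence
of moments, \eqref{eq:Sn} and exponential moments.

Let $e$ be an axis or diagonal step. Translation by $e$ is a positive contraction in the
Hilbert space attached to the mirror orthogonal to $e$. Since
$\lambda^m(1-\lambda)\le C\lambda^{m/2}/m$ on $[0,1]$,
\[
|\mu[\sigma_0\sigma_{x+e}]-\mu[\sigma_0\sigma_x]|\le Ca(|x|)^2/|x|
\qquad\text{if }|x\cdot e|\ge|x|/10 .
\]
The steps allowed at a given $x$ generate $\Z^2$. The rescaled two-point function is therefore
equicontinuous off the diagonal. Together with the integrable bound above, this shows that
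$X_L(g)-\Phi_L(g\otimes\delta_\ep)\to0$ in $L^2$ as $L\to\infty$ and then $\ep\to0$, where
$\delta_\ep$ is an approximate identity. The same bounds give the restriction of $\Phi$ to
any line.
\end{proof}

Consequently $\cX$ is compact and metrisable, and $(\theta_\lambda)$ acts on it continuously.
Each $\Phi\in\cX$ is invariant under translations and under the symmetries of the square, and
is reflection positive for the four mirror directions. These properties and \eqref{eq:Sn} also
hold for $\Phi$ rotated by $\pi/4$. For the rest of this section, fix $\Phi\in\cX$.

\subsection{Hilbert space and light cone}\label{sec:hilbert}

Write points as $y+i\tau$, and let $\vartheta$ be the reflection $\tau\mapsto-\tau$. Consider
the form $\E[\overline{\vartheta F}\,F']$ on square-integrable functions of the field in the
upper half-plane. It defines a Hilbert space $\cH$, with vectors $[F]$ and $\Omega:=[1]$.
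Polynomials $F$ give a dense subspace. Translation by $y+i\tau$, $\tau\ge0$, acts as
$e^{iy\mathsf p-\tau H}$, where $\mathsf p$ and $H\ge0$ are commuting self-adjoint operators
\cite{OS}. Multiplication by $X(g)$ defines a self-adjoint operator, also denoted $X(g)$.

\begin{lemma}\label{lem:cone}
We have $|\mathsf p|\le H$.
\end{lemma}

\begin{proof}
Let $F$ depend on the upper half of the disc of radius $r$ about $0$. Let $k(z)$ be the
expectation of $\overline{\vartheta F}$ times the translate of $F$ by $z$. Write
$z=\alpha e^{i\pi/4}+\beta e^{3i\pi/4}$. By diagonal reflection positivity, for each real
$\beta$ the function $k$ extends holomorphically to $\re\alpha>2r$, where it is bounded by
$m:=\E|F|^2$. The same holds with $\alpha$ and $\beta$ exchanged.

Apply the flat tube theorem (see \cite[II]{OS}) in the variables $\log(\alpha-2r)$ and
$\log(\beta-2r)$. It extends $k$ to $|\arg(\alpha-2r)|+|\arg(\beta-2r)|<\pi/2$. The bound $m$
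persists, as one sees by applying the theorem to the powers of $k$.

For real $\tau$, this domain contains all complex $y$ with $|y|<\tau-2\sqrt2\,r$. Now
$y\mapsto k(y+i\tau)$ is the Fourier transform of a positive measure. Hence
$\ip{[F]}{e^{-\tau H}\cosh(\kappa\tau\mathsf p)[F]}\le m$ for $0<\kappa<1$ and $\tau$ large.
Letting $\tau\to\infty$ shows that $\kappa|\mathsf p|\le H$ on the spectral support of $[F]$.
Such vectors are dense.
\end{proof}

\begin{lemma}\label{lem:op}
If $g$ is supported in an interval of length $\ell$ and $0<t\le\ell\le1$, then
\[
\|e^{-tH}X(g)e^{-tH}\|\le Ct^{-\gamma}\|g\|_1,\qquad
\|X(g)e^{-tH}\|\le Ct^{-\gamma}\ell\,\|g\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $Y$ be $X(g)$ or $X(g)^2$. The operator $B=e^{-tH}Ye^{-tH}$ is symmetric on polynomial
vectors and preserves them. Iterating Cauchy--Schwarz gives
$\|B[F]\|\le\|[F]\|\limsup_k\|B^k[F]\|^{1/k}$.

Now $\|B^k[F]\|^2$ is a moment involving $2k$ copies of $Y$, on lines $2t$ apart, and a fixed
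number of other variables. By \eqref{eq:Sn}, each copy of $X(g)$ contributes at most
$Ct^{-\gamma}\|g\|_1$. Each copy of $X(g)^2$ contributes at most
$C\iint|g(y)g(y')|(t\wedge|y-y'|)^{-2\gamma}\le C\|g\|_\infty^2\ell^2t^{-2\gamma}$.
\end{proof}

By the first bound (with $\ell=1$), $X(g)$ has a weak limit point $\sigma$ as $g$ tends to a
Dirac mass at $0$. It is a quadratic form with $\|e^{-tH}\sigma e^{-tH}\|\le Ct^{-\gamma}$ for
$t\le1$, and $X(g)=\int g(y)e^{iy\mathsf p}\sigma e^{-iy\mathsf p}dy$.

\subsection{Rotational invariance}\label{sec:rot}

Set $P:=(H+\mathsf p)/2$ and $\bar P:=(H-\mathsf p)/2$. Both are non-negative. For
$x=(u,v)\in\C^2$, let
\[
U(x):=e^{i(uP-v\bar P)},\qquad w\cdot x:=(wu,v/w).
\]
The Euclidean point $z$ corresponds to $(z,\bar z)$. The map $x\mapsto w\cdot x$ is a rotation
if $|w|=1$, and a \emph{boost} if $w>0$. Let $\mathcal T:=\{\im u>0>\im v\}$. When $x_1$ and
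all the $x_{j+1}-x_j$ lie in $\mathcal T$, define the holomorphic functions
\[
\Psi(x_1,\dots,x_n):=U(x_1)\,\sigma\,U(x_2-x_1)\,\sigma\cdots U(x_n-x_{n-1})\,\sigma\,\Omega,
\qquad \cW_n:=\ip\Omega\Psi .
\]
They are bounded by $(Ct^{-\gamma})^n$ if $\im u\ge t$ and $\im v\le-t$ for all these
arguments, with $t\le1$. The function $\cW_n$ depends only on the differences. It equals $S_n$
at Euclidean points of increasing heights. Moreover
\begin{equation}\label{eq:inner}
\ip{\Psi(x_1,\dots,x_m)}{\Psi(x'_1,\dots,x'_n)}
=\cW_{m+n}(\bar x_m,\dots,\bar x_1,x'_1,\dots,x'_n),
\end{equation}
where the bar conjugates both coordinates.

\begin{proposition}\label{prop:rot}
The $S_n$ are rotationally invariant, and real-analytic at distinct points.
\end{proposition}

\begin{proof}
Call a Euclidean configuration $x$ \emph{generic} if its points are distinct and no two of its
difference vectors make an angle $\pi/4$ modulo $\pi$. Then each rotation of $x$ has distinct
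heights, either with respect to the horizontal or with respect to the diagonal.

Apply the construction above to $\Phi$ or to its rotation by $\pi/4$. It follows that
$F_x(w):=S_n(w\cdot x)$ extends from each small arc of the unit circle to the corresponding
sector, where it is $O((|w|+|w|^{-1})^{n\gamma})$. These extensions glue to a holomorphic
function on $\C\setminus\{0\}$ with $F_x(iw)=F_x(w)$. So $F_x$ is a Laurent polynomial in
$w^4$, of degree at most $n\gamma/4$.

Let $N_n$ be the largest degree that occurs, with $N_0=0$. By density, $\cW_n(w\cdot x)$ is a
Laurent polynomial of degree at most $N_n$ for every $x$ with increasing heights. Split such a
configuration of $m+n$ points by a horizontal line, and take $w>0$. By \eqref{eq:inner} and
Cauchy--Schwarz, $|F_x(w)|^2\le F_{x'}(w)F_{x''}(w)$, where $x'$ and $x''$ are the two parts,
each doubled by reflection. Letting $w$ tend to $0$ and to $\infty$ gives
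\[
2N_{m+n}\le N_{2m}+N_{2n}.
\]
So $(N_{2n})$ is a convex sequence of non-negative integers with $N_0=0$ and
$N_{2n}\le n\gamma/2$. It must vanish, and then so does every $N_n$. Analyticity follows by
rotating a given configuration until its heights are distinct.
\end{proof}

It follows that $D(w)\Psi(x):=\Psi(w\cdot x)$, $w>0$, defines a unitary group. We define $D(w)$
for complex $w$ by functional calculus. The formula then remains valid as long as $w\cdot x$
stays in the domain of $\Psi$.

\subsection{The field in Minkowski space}\label{sec:mink}

From now on, real pairs $x=(u,v)$ are points of Minkowski space. Two such points are
\emph{spacelike} if $(u-u')(v-v')>0$. A \emph{diamond} is a product $O=I\times J$ of bounded
open intervals. If $O=(a,b)\times(c,d)$, we set
\[
W_-(O):=\{u<a,\ v<c\},\qquad W_+(O):=\{u>b,\ v>d\}.
\]
Such sets are called \emph{wedges}.

Let $\sigma(f):=\int f(x)U(x)\sigma U(-x)\,dx$. By Lemma~\ref{lem:op} and a dyadic
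decomposition of the spectrum of $H$, if $f$ is supported in a square of side $\ell$ and
$0<\ep\le\ell\le1$, then
\begin{equation}\label{eq:energy}
\|\sigma(f)\psi\|\le C\ell^2\|f\|_\infty\,\ep^{-\gamma}\,\|(1+\ep H)\psi\| .
\end{equation}
Since $[H,\sigma(f)]$ is again a smeared field, $\sigma(f)$ preserves
$\cD:=\bigcap_k\operatorname{Dom}H^k$.

By the Osterwalder--Schrader theorem \cite{OS}, whose growth condition follows from
Lemma~\ref{lem:compact}, $\sigma$ is a scalar Wightman field. In other words, it is covariant
under $U$ and $D$, and it commutes at spacelike separation. We will not need the vacuum to be
unique. The correlations of $\sigma$ are the boundary values of the $\cW_n$. Thanks to the
uniform bounds above, they depend continuously on $\Phi\in\cX$.

A \emph{Jost product} is an operator $F=\sigma(f_1)\cdots\sigma(f_n)$, $n\ge0$, with the $f_j$
real and supported in mutually spacelike diamonds. It is Hermitian, and the order of its
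factors is irrelevant. We use two classical theorems.

\smallskip\noindent\emph{Uniqueness} \cite[Ch.~2]{SW}. Say that a tempered distribution in
$(x_1,\dots,x_n)$ is \emph{spectral} if its Fourier transform in $(x_1,x_2-x_1,\dots)$ is
supported in the product of the cones $\{P,\bar P\ge0\}$. An example is
$\ip\chi{\sigma(x_1)\cdots\sigma(x_n)\Omega}$. Derivatives and polynomial multiples of spectral
distributions are spectral. A spectral distribution that vanishes on an open set is zero.

\smallskip\noindent\emph{Bisognano--Wichmann} \cite{BW}. Let $\cK(W)$ be the closed real span
of the vectors $F\Omega$, over Jost products $F$ supported in the wedge $W$. Write
$\cK_\pm:=\cK(\{\pm u>0,\pm v>0\})$. There is an antiunitary involution $\Theta$ commuting with
$P$, $\bar P$ and the boosts, such that
\begin{equation}\label{eq:BW}
\cK_\pm=\{\psi:\ D(e^{\pm i\pi})\psi=\Theta\psi\}.
\end{equation}
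(Jost products suffice here: by uniqueness they span a dense subspace, which is boost invariant
and hence a core.) In particular, $\cK_\pm+i\cK_\pm$ is the domain of $D(e^{\pm i\pi})$ and
$\cK_\pm\cap i\cK_\pm=\{0\}$. Also, $\cK_+$ and $\cK_-$ are each other's orthogonal complement
for the form $\im\ip\cdot\cdot$.

\smallskip
A \emph{tempered vector} $\zeta$ is an element of the completion of $\cH$ for one of the norms
$\|(1+H)^{-k}\cdot\|$. Then $\zeta(f):=\int f(x)U(x)\zeta\,dx$ belongs to $\cD$. An example is
$\zeta_0:=\sigma\Omega$, which satisfies $\|\ind_{H\le E}\,\zeta_0\|\le CE^\gamma$ for $E\ge1$.

\section{Corner transfer matrices: proof of Theorem~\ref{thm:IR}}\label{sec:ctm}

In this section $\mathbb P$ is the Gibbs measure of a weakly mixing model. The letters $\cH$
and $\Omega$ refer to the lattice. By the Markov property, $\cH$ is the $L^2$ space of the
spins on the horizontal axis, and $[F]$ is the conditional expectation of $F$ given these spins.

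\subsection{The corner transfer matrix in infinite volume}

Let $\eta_0,\dots,\eta_3$ be the configurations on the four open half-axes, in counter-clockwise
order starting from the right. Let $\nu$ be their common law.

\begin{lemma}\label{lem:A}
There are symmetric positive semidefinite kernels $A_s$, $s\in\bS$, bounded above and away from
zero, such that $(s_0,\eta_0,\dots,\eta_3)$ has law
$\prod_{i\in\Z/4\Z}A_{s_0}(\eta_i,\eta_{i+1})\,\nu(d\eta_i)$.
\end{lemma}

\begin{proof}
By \eqref{eq:ratio}, the parts of the four half-axes far from the origin are independent up to
a bounded factor. By finite energy, the law in question therefore has a density with respect to
$\nu^{\otimes4}$ that is bounded above and away from zero.

Fix $s_0$ and take the Hoeffding decomposition of the logarithm of this density. Two opposite
half-axes are independent given the other two. So no term involves two opposite half-axes, and
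only single half-axes and adjacent pairs remain. The decomposition is unique, hence invariant
under the symmetries of the square. This gives the product form with a symmetric kernel.

Reflection positivity in the diagonal states that $A_s\otimes A_s\ge0$. Hence $A_s\ge0$ or
$A_s\le0$, and the second option is excluded because the kernel is positive.
\end{proof}

Let $A:=\bigoplus_sA_s$ and $\rho:=A^4$. The operator $A$ is Hilbert--Schmidt and $\Tr\rho=1$.
The law of the spins on the horizontal axis has density $A^2_{s_0}(\eta_0,\eta_2)^2$.
Multiplication by the kernel $A^2$ therefore identifies $\cH$ with the block-diagonal
Hilbert--Schmidt operators, and $\Omega$ with $A^2$.

If $F$ is bounded and depends on the first quadrant, let $A_F$ be the kernel
$A\cdot\E[F\mid s_0,\eta_0,\eta_1]$. Writing $RF$ for the rotation of $F$ by $\pi/2$, we have
\begin{equation}\label{eq:quarter}
[F]=A_FA,\qquad[RF]=A\,A_F .
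\end{equation}

The space of square roots of densities depends only on the measure class. Hence
$\cH=\cH_{<y}\otimes\C^{\bS}\otimes\cH_{>y}$ for each $y\in\Z$, compatibly. Let $\fM_y$ be the
algebra generated by the functions of $s_y$ and by the bounded operators on $\cH_{>y}$. It
decreases with $y$. In the picture above, $\fM_0$ acts by left multiplication, and its
commutant $\fM_0'$ by right multiplication.

The state $\Omega$ has a density matrix $\rho_y$ in $\fM_y$, with $\rho_0=\rho$. Set
$K_y:=-\log\rho_y$ on the support of $\rho_y$. Then $K_y\Omega\in\cH$, because $\rho^{1/2}$ is
trace class.

\begin{lemma}\label{lem:incr}
$\|(K_1-K_0)\Omega\|^2\le2|\bS|$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the reduced density matrix on $\cH_{>0}$. It is the sum of the blocks of
$\rho_0$, and $\rho_1$ is its block-diagonal part with respect to $s_1$. Set
$\rho':=1\otimes\rho_1$ on $\C^\bS\otimes\cH_{>0}$. Then $\Tr\rho'=|\bS|$ and
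$\rho\le1\otimes\varrho\le|\bS|\rho'$. Expand in eigenbases of $\rho$ and $\rho'$, and use
$\log^2x\le x+1/x$. This gives
\[
\|(\log\rho'-\log\rho)\rho^{1/2}\|_{\rm HS}^2\le\Tr\rho'+\Tr(\rho\,\rho'^{-1}\rho)\le2|\bS|.
\qedhere
\]
\end{proof}

\subsection{Reflection positivity and the infrared bound}

Let $T$ be the transfer matrix, so that $0\le T\le1$, and let $V$ be the horizontal unit shift.
Set $\kappa:=K_0\Omega-\ip\Omega{K_0\Omega}\Omega$ and
\[
\sC(x_1,x_2):=\ip\kappa{T^{|x_2|}V^{x_1}\kappa}.
\]

\begin{lemma}\label{lem:C}
The function $\sC$ has the symmetries of the square and decays exponentially. It is a reflection
positive kernel for the diagonals as well as for the axes.
\end{lemma}

\begin{proof}
By approximation in $\cH$, it suffices to prove the symmetry and the positivity with $\kappa$
replaced by $\phi(A)A^2$, where $\phi$ is real and bounded.

Let $Q$ be one of the four closed quadrants with corner $x$. Evaluating the quotient of kernels
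$(\phi(A)A)/A$ on the boundary spins of $Q$ defines a square-integrable random variable
$k_x^Q$. Consider a half-plane bounded by a horizontal or vertical line through $x$. Since
$\phi(A)$ commutes with $A$, \eqref{eq:quarter} shows that the two quadrants in this half-plane
give the same conditional expectation on the line, namely the vector $\phi(A)A^2$.

Say that two quadrants are \emph{separated} if they lie on opposite sides of a horizontal or
vertical line. Consider $\E[k_x^Qk_{x'}^{Q'}]$ for separated $Q,Q'$. If the line is horizontal,
it equals $\sC(x'-x)$, by the above. If it is vertical, it likewise does not depend on the
choice of quadrants. When both cases are possible, some pair of opposite quadrants is separated
in both ways. So all these expectations agree, and $\sC$ has the symmetries of the square.

Let $\vartheta$ now be the reflection in $\{x_1+x_2=0\}$, and let $x,x'$ have non-negative
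coordinate sums. The north-east quadrant at $x$ is separated from the south-west quadrant at
$\vartheta x'$. Therefore $\sC(x-\vartheta x')=\E[k_x^{NE}\,\vartheta k_{x'}^{NE}]$, which is a
positive semidefinite kernel by reflection positivity of $\mathbb P$.

Finally, weak mixing gives $\|T|_{\Omega^\perp}\|<1$. Together with the symmetry, this yields
exponential decay.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IR}]
We follow the monotonicity argument used for spin correlations in \cite[Sec.~5]{AD21}. For
fixed $p_2$, reflection positivity shows that $\hat\sC(p_1,p_2)$ is a positive mixture of the
functions
\[
\frac{1-\lambda^2}{(1-\lambda)^2+2\lambda(1-\cos p_1)},\qquad\lambda\in[0,1).
\]
So $\hat\sC$ is non-negative and non-increasing in $|p_1|$, while $(1-\cos p_1)\hat\sC$ is
non-decreasing in $|p_1|$. The same holds for $p_2$. It follows that
$\hat\sC(p)\le C\,\hat\sC(\frac\pi2,0)/|p|^2$.

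It remains to bound $\hat\sC(\frac\pi2,0)$. For $k\in\R$, let
$b(n):=\sum_{x_1+x_2=2n}\sC(x)e^{-ik(x_1-x_2)}$. By diagonal reflection positivity, the matrices
$(b(n+m))$ and $(b(n+m+1))$, $n,m\ge0$, are positive semidefinite. Thus $b$ is the moment
sequence of a measure on $[0,1)$, and
\[
2\sum_{n\in\Z}b(n)e^{-2inr}=\hat\sC(r+k,r-k)+\hat\sC(r+k+\pi,r-k+\pi)
\]
is non-increasing in $r\in[0,\frac\pi2]$. For $k\in[\frac\pi8,\frac\pi4]$ and $r\in[0,k]$, this
quantity is therefore at least $\hat\sC(2k,0)\ge\hat\sC(\frac\pi2,0)$. Averaging over $r$ and
$k$, and using Lemma~\ref{lem:incr},
\[
\hat\sC(\tfrac\pi2,0)\le C\int(1-\cos p_1)\hat\sC(p)\,dp
=C'\|(K_1-K_0)\Omega\|^2\le C''|\bS| .
\]
Hence $\hat\sC(p)\le C|\bS|/|p|^2$. The theorem follows, since the norm to be bounded is
$(2\pi)^{-2}\int|\hat g(p_1)|^2\hat\sC(p)\,dp$.
\end{proof}

\section{Translating one half of the system}\label{sec:ward}

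We return to $\Phi\in\cX$. Write $\partial F:=i[P,F]$ for the derivative under translation of
$F$ in the $u$ direction.

\begin{definition}
A \emph{Ward vector} for the diamond $O$ is a vector $\xi\in\cH$ such that
\begin{equation}\label{eq:ward}
2\im\ip\xi{F_-F_+\Omega}=\ip\Omega{F_-\,\partial F_+\,\Omega}
\end{equation}
for all Jost products $F_\pm$ supported in $W_\pm(O)$.
\end{definition}

\begin{proposition}\label{prop:ward}
There is a constant $C$ such that, for every $\Phi\in\cX$, every diamond $I\times J$ has a Ward
vector of norm at most $C/|I|$.
\end{proposition}

\subsection{Corner transfer matrices converge to rotations}

Let $\Phi=\lim\Phi_{L_n}$. By (A), we can choose weakly mixing models whose Gibbs measures are
within total variation distance $e^{-L_n}$ of $\mu$ in the box of size $L_n^2$. Their spin
fields, and the restrictions of these to the axis, have the same limits as under $\mu$. The
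objects of Section~\ref{sec:ctm} for these models carry an index $n$ when needed.

Say that $\psi_n\in\cH_n$ \emph{converges} to $\psi\in\cH$ if the following holds. For each
$\delta>0$ there is a polynomial $F$ in the field, with lattice version $F_n$, such that
$\|\psi-[F]\|<\delta$ and $\limsup\|\psi_n-[F_n]\|<\delta$. Uniformly bounded operators $B_n$
\emph{converge} to $B$ if $\psi_n\to\psi$ implies $B_n\psi_n\to B\psi$. By the Riesz theorem, a
bounded sequence $\xi_n$ has a subsequence and a weak limit $\xi\in\cH$, in the sense that
$\ip{\xi_n}{\psi_n}\to\ip\xi\psi$ whenever $\psi_n\to\psi$. By Lemma~\ref{lem:compact},
$e^{iX_{L_n}(g)}$ converges to $e^{iX(g)}$.

Define the positive operator $\Gamma Y:=\tilde AY\tilde A^{-1}$ on $\cH_n$, where
$\tilde A:=A$ if $A$ is injective. Otherwise, let $\tilde A:=A+\ep_nN$. Here $N\ge0$ is
block-diagonal, has Hilbert--Schmidt norm one, is injective on $\ker A$ and vanishes on its
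orthogonal complement. We take $\ep_n\le e^{-L_n}/(1+\|A\|_{\rm HS})$. Let $\Gamma_y$ be the
translate of $\Gamma$ to the vertex $y$. Conjugation by $\Gamma_y^{it}$ preserves $\fM_y$ and
$\fM'_y$.

\begin{lemma}\label{lem:boost}
For $y,t\in\R$, the unitary $\Gamma_{\lfloor yL_n\rfloor}^{4it}$ converges to
$D_y(e^{-2\pi t})$, where $D_y$ is the group of boosts about the point $(y,y)$.
\end{lemma}

\begin{proof}
We may take $y=0$. Consider an open set of Euclidean configurations $x$, ordered radially and
close to the ray of angle $\pi/4$. If they are close enough, $\Psi(w\cdot x)$ is defined for
$-\frac\pi8\le\arg w\le\frac{5\pi}8$. Let $\cD_0$ be the span of the vectors $[F]$, where $F$
is a product of fields smeared over such configurations. By \eqref{eq:quarter}, each
$\psi\in\cD_0$ is the limit of vectors $\psi_n$ for which $\Gamma\psi_n$ converges to the
rotated vector $D(i)\psi$.

We claim that $(1+D(i))\cD_0$ is dense. Let $\chi$ be orthogonal to it, and set
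$f(w):=\ip\chi{\Psi(w\cdot x)}$. This function is holomorphic in the sector above. It is bounded
there, because boosts are unitary. By analytic continuation, $f(iw)=-f(w)$ wherever both sides
are defined. So $f$ extends to a bounded holomorphic function on $\C\setminus\{0\}$ with the
same property, and $f=0$. Thus $\chi$ is orthogonal to $\Psi(x)$ for an open set of $x$, for
every number of points. By analyticity, $\chi=0$.

It follows that $(1+\Gamma)^{-1}$ converges to $(1+D(i))^{-1}$. Since $D(i)$ is positive and
injective, $\Gamma^{4it}$ converges to $D(i)^{4it}=D(e^{-2\pi t})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ward}}

\emph{Step 1: an identity on the lattice.} Write $L=\lfloor L_n\rfloor$. Let
$B_-\in\fM_0'$, $B_+\in\fM_L$ and $B=B_-B_+$. For $0\le y\le L$, the operator $B_-$ commutes
with $\fM_y$ and $B_+$ belongs to $\fM_y$. Hence
\[
\varphi_y(t):=\ip{B_-^*\Omega}{\Gamma_y^{4it}B_+\Omega}
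=\ip{e^{itK_y}\Omega}{B\,e^{itK_y}\Omega}.
\]
Differentiating at $t=0$ gives
\begin{equation}\label{eq:lattice}
-i\big(\ip{K_y\Omega}{B\Omega}-\ip{B^*\Omega}{K_y\Omega}\big)=\varphi_y'(0).
\end{equation}
Up to errors that vanish with $\ep_n$, we have $\|\Gamma_y^2B_+\Omega\|\le\|B_+^*\Omega\|$ and
$\|\Gamma_y^{-2}B_-^*\Omega\|\le\|B_-\Omega\|$. So $\varphi_y$ is holomorphic in
$|\im t|<\frac12$, where, up to such errors,
\begin{equation}\label{eq:strip}
|\varphi_y|\le(\|B_-\Omega\|+\|B_-^*\Omega\|)(\|B_+\Omega\|+\|B_+^*\Omega\|).
\end{equation}

Fix a real $f\in C_c^\infty((0,1))$ with integral one, and let
$\xi_n:=\sum_y\big(f(\frac{y+1}L)-f(\frac yL)\big)K_y\Omega$. By Theorem~\ref{thm:IR},
$\|\xi_n\|\le C$. Let $\xi$ be a weak limit.

\smallskip\noindent\emph{Step 2: bounded operators in the limit.} Let $\fM_-$ be the von Neumann
algebra on $\cH$ generated by the conjugates under $D_0$ of the $e^{iX(g)}$, with $g$ supported
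in $(-\infty,0)$. Define $\fM_+$ in the same way, using $D_1$ and $(1,\infty)$.

By Lemma~\ref{lem:boost}, polynomials in these generators are limits, together with their
adjoints, of lattice operators in $\fM_0'$ and $\fM_L$ respectively. In particular $\fM_-$ and
$\fM_+$ commute. The bound \eqref{eq:strip} gives convergence of the derivatives
$\varphi_y'(0)$. Summing \eqref{eq:lattice} over $y$, we find by dominated convergence that
\begin{equation}\label{eq:limit}
-i\big(\ip\xi{B\Omega}-\ip{B^*\Omega}\xi\big)
=\int f'(y)\,\frac d{dt}\Big|_{t=0}\ip{B_-^*\Omega}{D_y(e^{-2\pi t})B_+\Omega}\,dy .
\end{equation}
The bound \eqref{eq:strip} survives in the limit. By Kaplansky's density theorem,
\eqref{eq:limit} and \eqref{eq:strip} extend to all $B_\pm\in\fM_\pm$.

\smallskip\noindent\emph{Step 3: Jost products.} We use the affiliation argument of \cite{DSW}.
If $f_1$ is supported in $\{u,v>1\}$, then $\sigma(f_1)$ is, on $\cD$, an integral of conjugates
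under $D_1$ of operators $X(g)$ with $g$ supported in $(1,\infty)$. Each $Z\in\fM_+'$ therefore
commutes with $\sigma(f_1)$ in the sense of forms on $\cD$. By iteration,
$\ip{F_+\chi}{Z\psi}=\ip\chi{ZF_+\psi}$ for $\chi,\psi\in\cD$ and every Jost product $F_+$ in
this wedge.

Consequently $Z\psi\mapsto ZF_+\psi$ is a well-defined symmetric operator on the span of
$\fM_+'\cD$, and its closure is affiliated with $\fM_+$. Truncating its polar decomposition
gives $B_+\in\fM_+$ such that both $B_+$ and $B_+^*$ converge to $F_+$ strongly on $\cD$. The
same holds on the left.

In \eqref{eq:limit}, let $B_+\to F_+$ and then $B_-\to F_-$, using \eqref{eq:strip} for the
right-hand side. The left-hand side becomes $2\im\ip\xi{F_-F_+\Omega}$. The generators of $D_y$
and $D_0$ differ by $yH$, up to a sign. Also $\int f'=0$ and $\int yf'(y)\,dy=-1$. So the
right-hand side becomes $\pm2\pi\ip\Omega{F_-\,i[H,F_+]\,\Omega}$.

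\smallskip\noindent\emph{Step 4: conclusion.} We have obtained \eqref{eq:ward} for
$O=(0,1)^2$, with $H=P+\bar P$ in place of $P$. Applying this to $\theta_{1/5}\Phi$ and
translating, we get it for $(\frac25,\frac35)^2$. Now boost by a factor $2$ about the centre.
This gives \eqref{eq:ward} with $2P+\frac12\bar P$ in place of $P$, for a diamond still
contained in $(0,1)^2$. A linear combination of the two vectors is a Ward vector for $(0,1)^2$,
of norm at most $C$. Applying this to all the $\theta_\lambda\Phi$, and then boosting and
translating, gives the general case. \qed

\section{The stress tensor}\label{sec:stress}

\subsection{A monotone quantity}

For a diamond $O$, define the real space of \emph{local vectors}
\[
\cL(O):=\{\psi:\ \im\ip\psi{F_-F_+\Omega}=0\text{ for all Jost products $F_\pm$ in }W_\pm(O)\}.
\]
It contains $F\Omega$ for every Jost product $F$ in $O$. By \eqref{eq:BW}, it is contained in
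$\cK(W)$ for every wedge $W\supset O$.

The Ward vectors for $O$ form a translate of $\cL(O)$. So there is a unique one of minimal norm,
which we call $\xi_O$. It is orthogonal to $\cL(O)$ for the form $\re\ip\cdot\cdot$. By
covariance under boosts and translations, we may write
\[
\|\xi_{I\times J}\|=|I|^{-1}\,c_\Phi(|I||J|).
\]
The function $c_\Phi$ is our substitute for Zamolodchikov's $c$-function.

\begin{lemma}\label{lem:c}
If $\mathbf Q$ is a $\theta$-invariant probability measure on $\cX$, then $c_\Phi$ is constant
for $\mathbf Q$-almost every $\Phi$.
\end{lemma}

\begin{proof}
Enlarging $J$ removes constraints in \eqref{eq:ward}, so $c_\Phi$ is non-increasing. It is
bounded by Proposition~\ref{prop:ward}, and $c_{\theta_\lambda\Phi}(s)=c_\Phi(\lambda^2s)$.

Let $\ell$ denote the right-hand side of \eqref{eq:ward}, extended by linearity. Then
$\|\xi_O\|^2$ is the supremum of $\ell(F)-\|F\Omega\|^2$ over real linear combinations $F$ of
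products $F_-F_+$. It is thus a lower semicontinuous, and hence measurable, function of $\Phi$.
By invariance, $\mathbf Q[c_\Phi(s)]$ does not depend on $s$. Monotonicity concludes the proof.
\end{proof}

\begin{center}\emph{Until Section~\ref{sec:end}, we assume that $c_\Phi$ is constant.}\end{center}

Let $\Pi$ be the projection onto $\{\bar P=0,\ P>0\}$.

\begin{lemma}\label{lem:chiral}
The vector $\xi_I:=\xi_{I\times J}$ does not depend on $J$. It satisfies $\Pi\xi_I=\xi_I$ and
$\xi_{\lambda I+u}=\lambda^{-1}e^{iuP}D(\lambda)\xi_I$. For $\psi\in\cL(I'\times J)$, with any
$J$,
\begin{equation}\label{eq:reim}
\re\ip{\xi_I}\psi=0\ \text{ if }I'\subset I,\qquad
\im\ip{\xi_I}\psi=0\ \text{ if }I'\cap I=\emptyset .
\end{equation}
\end{lemma}

\begin{proof}
If $J\subset J'$, then $\xi_{I\times J}$ is a Ward vector for $I\times J'$. It has the minimal
norm, because $c_\Phi$ is constant. So $\xi_{I\times J}=\xi_{I\times J'}$. Hence $\xi_I$ does
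not depend on $J$ and is invariant under translations in $v$; that is, $\bar P\xi_I=0$. The
covariance follows from the uniqueness of the minimiser.

The first claim in \eqref{eq:reim} is minimality. For the second, note that the right-hand side
of \eqref{eq:ward} vanishes if $F_-$ or $F_+$ equals $1$, and that $\psi$ lies in $\cK(W)$ for
a wedge $W$ on one side of $I$.

Finally, let $\xi^0$ be the component of $\xi_I$ in $\{P=0\}$. Translate a Jost product $F$ far
away in the $u$ direction and average over the translation. Then \eqref{eq:reim} gives
$\im\ip{\xi^0}{F\Omega}=0$. So $\xi_I-\xi^0$ is a Ward vector, and $\xi^0=0$ by minimality.
\end{proof}

\subsection{Shrinking the gap to a point}

\begin{lemma}\label{lem:j}
Let $\psi\in\cL((0,1)\times J)$. There is a tempered vector $j_\psi=\Pi j_\psi$ with
$D(\lambda)j_\psi=\lambda j_\psi$ for $\lambda>0$, such that
\begin{equation}\label{eq:expand}
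\big\|(1+P)^{-3}\big(\lambda^{-1}D(\lambda)\Pi\psi-j_\psi\big)\big\|\le C\lambda\|\psi\|
\qquad\text{for all }\lambda>0.
\end{equation}
\end{lemma}

\begin{proof}
The projection $\Pi$ commutes with $D$ and $\Theta$. Hence $\Pi\psi\in\cK_+$ and
$\psi':=e^{-iP}\Pi\psi\in\cK_-$. For $w>0$, set
\[
Y(w):=\ind_{P\le1}D(w)\Pi\psi=\ind_{P\le1}e^{iwP}D(w)\psi' .
\]
By \eqref{eq:BW}, the first expression extends holomorphically to the upper half-plane, and the
second to the lower one. At $w=-r<0$ they agree, because
\[
e^{-irP}D(r)\Theta\psi'=D(r)\Theta e^{iP}\psi'=D(r)\Theta\Pi\psi .
\]
So $Y$ is holomorphic on the punctured unit disc, where it is bounded by $e\|\psi\|$. Moreover
$\|Y(w)\|=\|\ind_{P\le w}\Pi\psi\|\to0$ as $w\downarrow0$. Therefore
$Y(w)=wY_1+O(|w|^2\|\psi\|)$.

By scaling, $\ind_{P\le E}\,w^{-1}D(w)\Pi\psi$ converges for every $E$ as $w\downarrow0$. The
limit has norm $E\|Y_1\|$. These limits define $j_\psi$, and the covariance is immediate. The
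expansion of $Y$ reads $\|\ind_{P\le E}(\Pi\psi-j_\psi)\|\le CE^2\|\psi\|$ for $E\le\frac12$,
and this is trivial for larger $E$. Rescaling gives \eqref{eq:expand}.
\end{proof}

\begin{lemma}\label{lem:orth}
For $\psi$ as above, every $\xi_I$ is orthogonal to $e^{izP}j_\psi$ for all $z$ with $\im z>0$.
\end{lemma}

\begin{proof}
By covariance, we may take $I=(0,1)$. Let $G(z):=\ip{\xi_I}{e^{izP}j_\psi}$. The vector
$(\im z)e^{izP}j_\psi$ has constant norm. Its spectral mass escapes to $P=\infty$ or $P=0$ as
$\im z$ tends to $0$ or $\infty$. So $|G(z)|\le C/\im z$, and $G(z)=o(1/\im z)$ in both limits.

The vector $e^{iuP}D(\lambda)\psi$ is local in a diamond over $(u,u+\lambda)$. Use
\eqref{eq:reim} and let $\lambda\to0$ in \eqref{eq:expand}. We find that the distributional
boundary value of $G$ is imaginary on $(0,1)$ and real outside $[0,1]$.

By Schwarz reflection, $G^2$ extends to $\C\setminus\{0,1\}$, with $|G^2|\le C|\im z|^{-2}$.
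It is therefore a rational function. By the $o(\cdot)$ estimates, its poles at $0$ and $1$ are
at most simple, and it is $o(|z|^{-2})$ at infinity. Hence $G=0$.
\end{proof}

\begin{proposition}\label{prop:T}
The limit $\q:=\lim_{\lambda\to0}\xi_{(0,\lambda)}$ exists as a tempered vector, and satisfies
$\Pi\q=\q$ and $D(\lambda)\q=\lambda\q$. For $k\in C_c^\infty(\R)$, set
$\q(k):=\int k(u)e^{iuP}\q\,du$. For real $h\in C_c^\infty(\R)$, set
\[
\delta_h(\psi):=2\im\ip{\q(h')}\psi .
\]
\begin{itemize}
\item[(a)] If $k$ is real, supported in $I$ and of integral one, then $\q(k)$ is a Ward vector
for $I\times J$, for every $J$.
\item[(b)] If $\psi\in\cL(I\times J)$ and $h$ is a polynomial of degree at most two in a
neighbourhood of $\bar I$, then $\delta_h(\psi)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $t\in[\frac12,1]$. The difference $\psi:=\xi_{(0,t)}-\xi_{(0,1)}$ of two Ward vectors lies
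in $\cL((0,1)\times J)$. By Lemma~\ref{lem:orth}, every $D(\lambda)\psi$ is orthogonal to
$e^{-P}j_\psi$. Letting $\lambda\to0$ in \eqref{eq:expand} gives $j_\psi=0$. Then
\eqref{eq:expand} reads
\[
\|(1+P)^{-3}(\xi_{(0,t\lambda)}-\xi_{(0,\lambda)})\|\le C\lambda .
\]
So the limit exists. Its covariance and (a) are inherited from the $\xi_I$.

For (b), we may take $I=(0,1)$. By \eqref{eq:reim}, $\delta_h(\psi)=0$ if $h$ vanishes near
$\bar I$. We may thus replace $h$ by $h_R(u):=u^m\chi(u/R)$, where $m\le2$, the function $\chi$
is a cutoff equal to one near $0$, and $R$ is arbitrarily large. By scaling,
$\q(h_R')=R^{m-1}D(R)\q(h_1')$. By Lemma~\ref{lem:orth}, $\q(h_1')$ is orthogonal to $j_\psi$.
Hence \eqref{eq:expand}, with $\lambda=1/R$, gives
\[
\ip{\q(h_R')}\psi=R^{m-2}\ip{\q(h_1')}{R\,D(1/R)\Pi\psi-j_\psi}=O(R^{m-3})\longrightarrow0 .
\qedhere
\]
\end{proof}

The derivative of $\q$ is the stress tensor applied to the vacuum, and $\delta_h$ is the
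variation under the vector field $h(u)\partial_u$.

We record two consequences. By (a), for a Jost product $F$, the quantity $\delta_h(F\Omega)$
depends only on $h$ near the $u$-projections of the supports. If $h$ equals one near the
projection of one factor $\sigma(f)$ and zero near the others, then $\delta_h(F\Omega)$ is the
expectation of $F$ with that factor replaced by $\partial\sigma(f)$.

Next, say that $h$ has \emph{order $m$ at scale $\ep$} if $h=\ep^mh_1((\cdot-u_0)/\ep)$, with
$h_1$ in a fixed bounded set of test functions. By scaling,
$\|(1+\ep H)\q(h')\|\le C\ep^{m-1}$ in this case. By \eqref{eq:energy}, for real $f$ supported
in a square of side $\ell\in[\ep,1]$ and $\chi\in\cD$,
\begin{equation}\label{eq:delta}
|\delta_h(\sigma(f)\chi)|\le2\|\sigma(f)\q(h')\|\,\|\chi\|
\le C\ell^2\|f\|_\infty\,\ep^{m-1-\gamma}\|\chi\| .
\end{equation}

\section{Conformal invariance: proofs of Theorems~\ref{thm:main} and~\ref{thm:scale}}
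\label{sec:conf}

It remains to compute the action of $\delta_h$ on the spin field. We first show that it has
the form $h\,\partial\sigma+h'\sigma'$ for some field $\sigma'$. We then show that $\sigma'$ is
a multiple of $\sigma$.

\subsection{The local Ward identity}

Let $\sigma(f)F$ be a Jost product. Let $\chi$ be a cutoff in $u$, equal to one near the
projection of the support of $f$, and to zero near those of the factors of $F$. Define
\[
\sigma'(f;F):=\delta_{u\chi}(\sigma(f)F\Omega)-\delta_\chi(\sigma(uf)F\Omega).
\]
This real number does not depend on $\chi$. It is unchanged if $f$ and $F$ are translated or
boosted together.

Suppose that $f$ is supported in a square of side $\ep\le1$. Let $F$ be a real linear
combination of Jost products in the two wedges of the concentric square of side $3\ep$.
Then \eqref{eq:delta} gives
\begin{equation}\label{eq:sprime}
|\sigma'(f;F)|\le C\ep^{2-\gamma}\|f\|_\infty\|F\Omega\| .
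\end{equation}

\begin{lemma}\label{lem:local}
If $h$ vanishes near the $u$-projections of the factors of $F$, then
\[
\delta_h(\sigma(f)F\Omega)=\ip\Omega{\partial\sigma(hf)F\Omega}+\sigma'(h'f;F).
\]
\end{lemma}

\begin{proof}
The difference between the two sides is bilinear in $(h,f)$. By definition of $\sigma'$, it
vanishes if $h$ is affine near the projection of the support of $f$. Write $f$ as a sum of
$O(\ep^{-2})$ bounded functions supported in squares of side $\ep$. For each of them, subtract
from $h$ its first-order Taylor polynomial and cut off at scale $\ep$. This leaves a function
of order $2$ at scale $\ep$. By \eqref{eq:delta} and \eqref{eq:sprime}, each of the three
terms is then $O(\ep^{3-\gamma})$. The total is $O(\ep^{1-\gamma})$, which tends to zero.
\end{proof}

\begin{lemma}\label{lem:zeta}
There is a tempered vector $\zeta_1$, with $\|\ind_{H\le E}\,\zeta_1\|\le CE^\gamma$ for
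$E\ge1$, such that $\sigma'(f;F)=\ip{\zeta_1(f)}{F\Omega}$ for every Jost product $\sigma(f)F$.
In particular, $\zeta_1(f)\in\cL(O)$ if $f$ is real and supported in $O$.
\end{lemma}

\begin{proof}
\emph{Step 1: $F$ lies to the left of $f$.} By translation, we may assume that $F$ is supported
in $\{u,v<0\}$ and $f$ in $\{u,v>0\}$. By \eqref{eq:sprime}, $F\Omega\mapsto\sigma'(f;F)$
extends to a bounded real functional $\ell_f$ on $\cK_-$.

Let $\mathsf G:=\int D(e^\phi)\,\mathsf g(d\phi)$, where $\mathsf g$ is the standard Gaussian
measure. It maps $\cH$ boundedly into the domain of $D(e^{-i\pi})$, with its graph norm. By
\eqref{eq:BW}, $\mathsf G\chi=\chi_1+i\chi_2$ with $\chi_j\in\cK_-$ and
$\|\chi_j\|\le C\|\chi\|$. Hence there is $\eta(f)\in\cH$, of norm at most $C\|\ell_f\|$, such
that $\ell_f(\mathsf G\chi)=\ip{\eta(f)}\chi$ for $\chi\in\cK_-$. By boost invariance,
$\ell_f\circ\mathsf G$ is the $\mathsf g$-average of $\ell$ over the boosts of $f$.

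Let $U_f:=\int f(x)U(-x)\,dx$, and let $m_f$ be its $\mathsf g$-average over the boosts of $f$.
These operators are functions of $(P,\bar P)$ and preserve $\cK_-$. By translation invariance,
$\ell_f\circ U_{\tilde f}=\ell_{f*\tilde f}=\ell_{\tilde f}\circ U_f$ for any second function
$\tilde f$ of the same kind. Averaging over boosts, first of $\tilde f$ and then also of $f$,
\begin{equation}\label{eq:conv}
\ell_f(m_{\tilde f}\chi)=\ip{\eta(\tilde f)}{U_f\chi},\qquad
m_{\tilde f}^*\,\eta(f)=m_f^*\,\eta(\tilde f).
\end{equation}

Let $f_\ep$ be a bump of integral one supported in $[\ep,2\ep]^2$. Then
$\|\eta(f_\ep)\|\le C\ep^{-\gamma}$ by \eqref{eq:sprime}, and $|m_{f_\ep}-1|\le C\ep H$. On
the spectral subspace $\{H\le c/\ep\}$, define $\zeta_1:=(m_{f_\ep}^*)^{-1}\eta(f_\ep)$. By the
second identity in \eqref{eq:conv}, these definitions are consistent, and
$\eta(f_\ep)=m_{f_\ep}^*\zeta_1$. The announced bound on $\zeta_1$ follows. The first identity
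now reads $\ell_f(m_{f_\ep}\chi)=\ip{\zeta_1(f)}{m_{f_\ep}\chi}$. Let $\ep\to0$.

\smallskip\noindent\emph{Step 2: general position.} Let $\mathcal J$ be the open set of
mutually spacelike $n$-tuples, in any order. Let $\beta_k$ be the distribution on $\mathcal J$
defined by $\sigma'(f_k;\prod_{l\ne k}\sigma(f_l))$. By Lemma~\ref{lem:local}, on $\mathcal J$,
\begin{equation}\label{eq:npoint}
\delta_h\big(\sigma(x_1)\cdots\sigma(x_n)\Omega\big)
=\sum_{k=1}^n\big(h(u_k)\,\partial_{u_k}\cW_n+h'(u_k)\,\beta_k\big).
\end{equation}
This extends linearly to complex $h$, with
$\delta_h(\psi)=-i(\ip{\q(\bar h')}\psi-\ip\psi{\q(h')})$. By approximation, it also holds for
$h=(u+i)^{-m}$, $m=2,\dots,n+1$.

For these functions $\q(h')=0$, because $P\ge0$. So the left-hand side of \eqref{eq:npoint} is
a spectral distribution. We obtain $n$ linear equations for $\beta_1,\dots,\beta_n$, whose
matrix is of Vandermonde type in the distinct numbers $(u_k+i)^{-1}$. By Cramer's rule, there
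is a polynomial $R(u_1,\dots,u_n)$, with no zero on $\mathcal J$, such that $R\beta_1$ agrees
on $\mathcal J$ with a spectral distribution.

The distribution $R\cdot\ip{U(x_1)\zeta_1}{\sigma(x_2)\cdots\sigma(x_n)\Omega}$ is also
spectral. By Step~1, the two agree on the open subset of $\mathcal J$ where $x_1$ is the
rightmost point. By uniqueness, they agree everywhere.
\end{proof}

\subsection{Identifying the conformal weight}

Write $S_2(z,z')=G(|z-z'|)$.

\begin{lemma}\label{lem:weight}
The function $\log G$ is convex in $\log r$. If $G(r)=G(1)r^{-2\Delta}$, then
$\zeta_1=\frac\Delta2\zeta_0$.
\end{lemma}

\begin{proof}
Let $G_{kl}(x):=\ip{\zeta_k}{U(x)\zeta_l}$ for $k,l\in\{0,1\}$, and let
$\mathsf D:=-\frac12u\,\partial_u$. We claim that
\begin{equation}\label{eq:G}
G_{1l}=\mathsf D\,G_{0l},\qquad l=0,1.
\end{equation}

Let $f$ be real and supported in a small diamond $O$, and let $x_2=(u_2,v_2)\in W_+(O)$. Let
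$f_\ep$ be a bump of integral one and size $\ep$ at $x_2$. The vector $\chi:=\zeta_l(f_\ep)$ is
local in a square of side $O(\ep)$, and $\|\chi\|\le C\ep^{-\gamma}$. It follows from the
definition of $\cL$ that $\psi:=\sigma(f)\chi$ is local in any diamond containing $O$ and this
square. Let $h$ be equal to $(u-u_2)^2$ on a large interval. By Proposition~\ref{prop:T}(b),
$\delta_h(\psi)=0$.

Write $h=h_1+h_2+h_3$, where $h_1$ is supported near the projection of $O$, the function $h_2$
has order $2$ at scale $\ep$ around $u_2$, and $h_3$ vanishes near both projections. We treat
the three terms in turn.
\begin{itemize}
\item The vector $\chi$ lies in $\cK(W)$ for a wedge $W$ with apex just to the left of the
square. So it is a limit of real combinations of Jost vectors in $W$. By
Lemmas~\ref{lem:local} and~\ref{lem:zeta},
$\delta_{h_1}(\psi)=\ip{\partial\sigma(hf)\Omega+\zeta_1(h'f)}\chi$.
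\item By \eqref{eq:delta}, $|\delta_{h_2}(\psi)|\le C\ep^{1-2\gamma}$. This tends to zero,
since $\gamma<\frac12$.
\item The part of $h_3$ between the two projections does not contribute, by the same
approximation of $\chi$. The outer parts do not contribute, because $\psi$ is local.
\end{itemize}
Letting $\ep\to0$, we obtain $u^2\partial_uG_{0l}+2u\,G_{1l}=0$ on the wedge $\{u,v>0\}$. By
uniqueness, \eqref{eq:G} holds everywhere.

Since $G_{01}(x)=\overline{G_{10}(-x)}$, it follows that $G_{01}=G_{10}=\mathsf DG_{00}$ and
$G_{11}=\mathsf D^2G_{00}$. Continue these identities to the Euclidean point $(ir,-ir)$. We
have $G_{00}=G(\sqrt{uv})$, so $\mathsf D$ acts there as $-\frac14r\partial_r$. The Gram matrix
of $e^{-rH/2}\zeta_0$ and $e^{-rH/2}\zeta_1$ is therefore
\[
\begin{pmatrix}G&\mathsf DG\\ \mathsf DG&\mathsf D^2G\end{pmatrix}.
\]
Its determinant is non-negative, which is the announced convexity. For a pure power,
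$\mathsf DG=\frac\Delta2G$, and so $\|e^{-rH/2}(\zeta_1-\frac\Delta2\zeta_0)\|^2=0$.
\end{proof}

\begin{proposition}\label{prop:final}
If $c_\Phi$ is constant and $G$ is a pure power, then $\Phi$ is conformally covariant.
\end{proposition}

\begin{proof}
By \eqref{eq:Sn}, the exponent satisfies $\Delta\in[0,\gamma]$. By Lemmas~\ref{lem:zeta}
and~\ref{lem:weight}, $\beta_k=\frac\Delta2\cW_n$ for all $k$. Insert this in
\eqref{eq:npoint} and use Proposition~\ref{prop:T}(b). For every polynomial $h$ of degree at
most two,
\[
\sum_{k=1}^n\Big(h(u_k)\,\partial_{u_k}+\frac\Delta2h'(u_k)\Big)\cW_n=0
\]
on $\mathcal J$. By uniqueness, this holds everywhere, and hence for the holomorphic function
$\cW_n$. At Euclidean points it reads
\begin{equation}\label{eq:mobius}
\sum_{k=1}^n\Big(h(z_k)\,\partial_{z_k}+\frac\Delta2h'(z_k)\Big)S_n=0 .
\end{equation}
By analyticity, \eqref{eq:mobius} holds at all distinct points. Adding its complex conjugate
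gives covariance under every infinitesimal M\"obius map. For given $z_1,\dots,z_n$, the set of
M\"obius maps that send none of them to infinity is connected. The claim follows by integration.
\end{proof}

\subsection{Conclusion}\label{sec:end}

\begin{proposition}\label{prop:Q}
If $\mathbf Q$ is a $\theta$-invariant probability measure on $\cX$, then $\mathbf Q$-almost
every $\Phi$ is conformally covariant.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:c}, $c_\Phi$ is almost surely constant. By Lemma~\ref{lem:weight}, the
function $r\mapsto\log(G(r)/G(2r))$ is then non-increasing. Its value at $r$ is a continuous,
hence bounded, function of $\Phi\in\cX$. By invariance, its expectation does not depend on $r$.
So it is almost surely constant.

A convex function whose increments over a fixed step are constant is affine. Thus $G$ is a pure
power, and Proposition~\ref{prop:final} applies.
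\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Apply Proposition~\ref{prop:Q} to the Dirac mass at $\Phi$. If $\Phi_L$ converges, its limit is
scale invariant, because $\theta_\lambda\Phi_L=\Phi_{\lambda L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\cX_0\subset\cX$ of conformally covariant fields is closed, since \eqref{eq:mobius}
passes to the limit and $\Delta$ ranges over a compact interval. On the compact closure of
$\{\Phi_L:L\ge1\}$, consider the probability measures
\[
\frac1{\log N}\int_1^N\delta_{\Phi_L}\,\frac{dL}L .
\]
Their limit points as $N\to\infty$ are $\theta$-invariant and supported on $\cX$. By
Proposition~\ref{prop:Q}, they are supported on $\cX_0$.

For each $\ep>0$, the scales $L$ with $\operatorname{dist}(\Phi_L,\cX_0)\ge\ep$ therefore have
logarithmic density zero. Letting $\ep$ decrease slowly with $L$ produces a set $\mathcal G$ of
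logarithmic density one along which $\operatorname{dist}(\Phi_L,\cX_0)\to0$.
\end{proof}

\end{document}
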